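# Singular Systems on the Moment Curve and on the Cantor Set

Claude

*Autonomous unpublished manuscript*

**Abstract.** A real matrix is singular if Dirichlet's theorem holds for it with an arbitrarily small constant. We study singular matrices whose entries are confined to a thin set. For every $n\ge2$, we construct transcendental numbers $\xi$ such that $(\xi,\xi^2,\dots,\xi^n)$ is singular. To our knowledge, their existence was open for every $n\ge3$. These numbers improve Dirichlet's theorem at height $H$ by a factor $(\log H)^{1-o(1)}$, and they form a set of packing dimension at least $1/(n+1)$. We also prove that, for $mn>1$, the singular $m\times n$ matrices with entries in the middle-third Cantor set have packing dimension exactly $\frac{\log2}{\log3}\,mn\,(1-\frac1{m+n})$. The upper bound on the Cantor set adapts the conditioning and whitening method that Lévêque, Vignat and Yüksel used for correlated Wishart matrices.

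## I. Introduction

Dirichlet's theorem guarantees that a system of real linear forms takes small values at integer points of every size. Khintchine [2] found systems, now called singular, for which the constant in this theorem can be made arbitrarily small although the coefficients satisfy no rational relation. Dani [3] identified singular systems with divergent orbits in the space of lattices.

When the coefficients are free, the size of the singular set is known. Cheung [4] computed its Hausdorff dimension for pairs, and Cheung and Chevallier [5] for vectors. For $m\times n$ matrices with $mn>1$, the Hausdorff and packing dimensions equal $mn(1-\frac1{m+n})$, by the work of Kadyrov, Kleinbock, Lindenstrauss and Margulis [6] and of Das, Fishman, Simmons and Urbański [7]. Much less is known when the coefficients are constrained. We consider two classical constraints.

The first is the moment curve $(\xi,\dots,\xi^n)$, where the linear forms are the values at $\xi$ of integer polynomials. Davenport and Schmidt [8] began the study of improvements to Dirichlet's theorem on the parabola. Kleinbock and Weiss [9] proved that singular vectors have measure zero on every nondegenerate manifold. Nontrivial singular vectors do exist on connected analytic manifolds of dimension at least two that lie in no rational hyperplane [9], [10], but the argument does not apply to curves. For $n=2$, Roy's extremal numbers [11] provide examples, which even gain a power of the height. For $n\ge3$, we know of no earlier transcendental example.

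The second constraint is the middle-third Cantor set. Bugeaud, Cheung and Chevallier [12, Problem 6] asked for the Hausdorff dimension of the singular pairs with entries in this set. Khalil [13] proved an upper bound for vectors. Aggarwal and Ghosh [14] obtained the same bound for the packing dimension, and a non-explicit dimension drop for matrices. Their paper also reviews lower bounds due to Schleischitz. Kim and Park [15] study weighted singular vectors in self-similar sets. We know of no earlier exact value for either dimension.

In this paper, we settle the existence question on the moment curve for all $n$. We also determine the packing dimension on the Cantor set for all matrix sizes.

In both problems, one has to control two correlated objects that degenerate together. Lévêque, Vignat and Yüksel [1] met this difficulty for the spectra of two Wishart matrices $W_1$ and $W_1+W_2$. They factor the second determinant through the first, condition on $W_1$, and whiten what is left. This leaves a small-ball problem on a compact group, which they solve one Gram–Schmidt column at a time. On the Cantor set, their method carries over directly and gives the sharp upper bound. On the moment curve, our argument is arithmetic and has a formal resemblance to theirs. The determinant is the resultant of two polynomials, whitening is evaluation at the roots of the first, and the compact group is the torus defined by the units of a number field.

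Section II states the results, and Section III collects standard tools. Section IV presents the two whitening reductions. Section V derives the theorems from two small-ball estimates, which are proved in Section VI.

## II. Model and Results

Let $m,n\ge1$ and $d=m+n$, and let $|\cdot|$ be the maximum norm. A real $m\times n$ matrix $A$ is *singular* if, for every $\epsilon>0$ and all large $Q$, there are $p\in\mathbb Z^m$ and $q\in\mathbb Z^n$ with
$$0<|q|\le Q,\qquad |Aq+p|\le\epsilon\,Q^{-n/m}.$$
We write $\mathrm{Sing}_{m,n}$ for the set of such matrices and $\dim_P$ for packing dimension. The height $H(P)$ of a polynomial $P$ is the largest modulus of its coefficients.

**Theorem 1.** *Let $n\ge2$. There is a set of transcendental real numbers $\xi$, of packing dimension at least $1/(n+1)$, with the following property. For every $\delta>0$ and all large $H$, some nonzero $P\in\mathbb Z[x]$ satisfies*
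$$\deg P\le n,\qquad H(P)\le H,\qquad |P(\xi)|\le H^{-n}(\log H)^{-1+\delta}.\tag{1}$$
*In particular, $(\xi,\xi^2,\dots,\xi^n)$ is singular.*

Let $\mathcal C$ be the middle-third Cantor set, and put $s=\log2/\log3$.

**Theorem 2.** *If $(m,n)\ne(1,1)$, then*
$$\dim_P\big(\mathrm{Sing}_{m,n}\cap\mathcal C^{m\times n}\big)=s\,mn\Big(1-\frac1{m+n}\Big).\tag{2}$$

For pairs, the value is $\frac43\cdot\frac{\log2}{\log3}$.

*Remark 1.* Rational relations do not account for (2). A relation $Aq+p=0$ with $q\ne0$ makes one column of $A$ an affine function of the others. The matrices in $\mathcal C^{m\times n}$ that satisfy such a relation therefore have packing dimension at most $s\,m(n-1)$, which is smaller than (2). The same argument applies to $A^T$.

Throughout, $X\lesssim Y$ means $X\le CY$, and $X\asymp Y$ means $X\lesssim Y\lesssim X$. Unless stated otherwise, the constants depend only on the dimensions and on fixed exponents.

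## III. Preliminaries

### A. Lattices

For $(y,q)\in\mathbb R^m\times\mathbb R^n$, put
$$u_A(y,q)=(y+Aq,\,q),\qquad g_t(y,q)=(e^{t/m}y,\,e^{-t/n}q).$$
Let $\operatorname{sys}(\Lambda)$ be the length of a shortest nonzero vector of a lattice $\Lambda$. By [3], $A$ is singular if and only if $\operatorname{sys}(g_tu_A\mathbb Z^d)\to0$ as $t\to\infty$. Passing to dual lattices shows that $A$ is singular if and only if $A^T$ is.

We give $\bigwedge^j\mathbb R^d$ its Euclidean norm $\|\cdot\|$. The coordinates of $v\in\bigwedge^j\mathbb R^d$ are written $v_{I,J}$, where $I\subset\{1,\dots,m\}$, $J\subset\{1,\dots,n\}$ and $|I|+|J|=j$. The covolume $\|V\|$ of a sublattice $V$ is the norm of the wedge product of a basis. Primitive sublattices satisfy [16, Lemma 5.6]
$$\|V\cap V'\|\,\|V+V'\|\le\|V\|\,\|V'\|.\tag{3}$$

### B. Trees and Packing Dimension

Packing dimension is countably stable and is at most upper box dimension. Conversely, a nonempty compact set has packing dimension at least $\sigma$ if all its nonempty relatively open subsets have upper box dimension at least $\sigma$. This follows from Baire's theorem; see [18, Chapter 3].

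**Lemma 1.** *Let each node $\nu$ of a rooted tree carry a nonempty compact set $\Omega_\nu$ and have $N_\nu$ children, where $2\le N_\nu<\infty$. Suppose that the children's sets lie in $\Omega_\nu$ and are at least $r_\nu>0$ apart. Suppose also that, along every branch,*
$$\operatorname{diam}\Omega_\nu\to0,\qquad \liminf\frac{\log N_\nu}{\log(1/r_\nu)}\ge\sigma.$$
*Then the set of limits of branches has packing dimension at least $\sigma$.*

Indeed, a neighborhood of the limit of a branch contains $\Omega_\nu$ for all deep nodes $\nu$ on that branch. It therefore contains $N_\nu$ limits of branches that are $r_\nu$ apart.

### C. The Cantor Set

A *cylinder* of depth $k$ in $\mathcal C$ is obtained by fixing the first $k$ ternary digits. A *box* in $\mathcal C^{m\times n}$ is a product of cylinders. Let $\mu$ be the probability measure on $\mathcal C^{m\times n}$ under which all digits are independent and uniform on $\{0,2\}$. Under $\mu$, an entry lies in a given interval of length $\delta$ with probability $\lesssim\delta^s$.

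The next two lemmas are standard, and their proofs are in the appendix. Lemma 2(a) goes back to Utz [19]. Lemma 3 is a special case of the nondivergence theorem of Kleinbock, Lindenstrauss and Weiss [17, Theorem 4.3].

**Lemma 2.** *(a) If $1\le|\gamma|\le3$, then $\mathcal C+\gamma\mathcal C$ is an interval.*

*(b) If $x\in\mathcal C^n$, $q\in\mathbb Z^n$ and $q\cdot x\in\mathbb Z$, then $x$ is a limit of rational points $x'\in\mathcal C^n$ with $q\cdot x'=q\cdot x$.*

**Lemma 3.** *Let $\Psi:\mathbb R^{m\times n}\to\mathrm{SL}_d(\mathbb R)$. Suppose that, for $0<j<d$ and every nonzero decomposable $v\in\bigwedge^j\mathbb Z^d$, the vector $\Psi(X)v$ is affine in each entry of $X$ separately, and*
$$\sup_{X\in\mathcal C^{m\times n}}\|\Psi(X)v\|\ge1.$$
*Then $\mu\{X:\operatorname{sys}(\Psi(X)\mathbb Z^d)<\delta\}\lesssim\delta^{s/2}$ for all $\delta>0$.*

## IV. Computation Method

### A. Whitening a Pair of Polynomials

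Let $n\ge2$. Fix $F\in\mathbb Z[x]$ of degree $n$, with leading coefficient $h>0$ and real roots $\alpha_1,\dots,\alpha_n$ satisfying
$$|\alpha_i-i|\le\tfrac14.\tag{4}$$
Then $H(F)\asymp|F'(\alpha_i)|\asymp h$. For $G\in\mathbb Z[x]$ of degree at most $n$, set
$$R(F,G)=h^n\prod_{i=1}^n|G(\alpha_i)|.\tag{5}$$
When $\deg G=n$, this is the modulus of the resultant, which is symmetric in $F$ and $G$.

Formula (5) is the Schur factorization of the Sylvester determinant. The Schur complement is multiplication by $G$ modulo $F$, and evaluation at the roots of $F$ diagonalizes it. We therefore describe $G$ by the whitened coordinates $b_i=G(\alpha_i)/F'(\alpha_i)$. By partial fractions, there is a rational number $c$ such that
$$G(x)=F(x)\Big(c+\sum_{i=1}^n\frac{b_i}{x-\alpha_i}\Big).\tag{6}$$

Adding a multiple of $F$ to $G$ changes only $c$. For positive $\ell\in c+\mathbb Z$, put $F_\ell=G+(\ell-c)F$. This integer polynomial has leading coefficient $h\ell$, and $R(F,F_\ell)=R(F,G)$. For large $\ell$, each of its roots is governed by a single coordinate $b_i$.

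**Lemma 4.** *Suppose that $0<|b_i|\le B$ for all $i$, that $|b_1|\le1\le B$, and that $L\ge8nB$. For $\ell\in(c+\mathbb Z)\cap[L,2L]$, the polynomial $F_\ell$ has $n$ distinct real roots $\alpha_i^\ell$, with*
$$\frac{2|b_i|}{3\ell}\le|\alpha_i^\ell-\alpha_i|\le\frac{2|b_i|}{\ell}.\tag{7}$$
*Two distinct such values $\ell,\tilde\ell$ satisfy $|\alpha_1^\ell-\alpha_1^{\tilde\ell}|\gtrsim|b_1|/L^2$.*

*Proof.* The intervals $|x-\alpha_i|\le2|b_i|/\ell$ have radius at most $1/8$, so they are disjoint. On the $i$-th interval, the function $\psi_i(x)=\sum_{k\ne i}b_k/(x-\alpha_k)$ has modulus at most $4nB\le\ell/2$. Hence
$$(x-\alpha_i)(\ell+\psi_i(x))+b_i$$
has a zero there, and this zero satisfies (7). By (6), it is a root of $F_\ell$.

For $x=\alpha_1^\ell$ and $\tilde x=\alpha_1^{\tilde\ell}$, subtracting the two root equations gives
$$1\le|\ell-\tilde\ell|\le|x-\tilde x|\sum_{i=1}^n\frac{|b_i|}{|x-\alpha_i|\,|\tilde x-\alpha_i|}\lesssim|x-\tilde x|\,\frac{L^2}{|b_1|}.\qquad\blacksquare$$

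We want to make $b_1$ very small, keep $b_2,\dots,b_n$ comparable, and leave the resultant unchanged. Suppose that $F$ is irreducible over $\mathbb Q$. The values $G(\alpha_1)$ form the module
$$M=\mathbb Z+\mathbb Z\alpha_1+\dots+\mathbb Z\alpha_1^n\subset\mathbb Q(\alpha_1).$$
A unit $\varepsilon$ with $\varepsilon M=M$ acts on the whitened coordinates by $b_i\mapsto\varepsilon_ib_i$, where $\varepsilon_i$ is the conjugate of $\varepsilon$ corresponding to $\alpha_i$. This action preserves (5). The following estimate is proved in Section VI.

**Proposition 1.** *Let $F$ be irreducible and satisfy (4), with $h$ large. There are a unit $\varepsilon$ with $\varepsilon M=M$ and a number $\tau$ such that*
$$\big|\log|\varepsilon_i|-\tau\big|\le1\quad(2\le i\le n),\qquad(\log h)^3\le\tau\le h^{n-1+o(1)}.$$
*Here $o(1)\to0$ as $h\to\infty$, uniformly in $F$.*

### B. Whitening a Pair of Determinants

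Let $w_j=\min\{j/m,\,(d-j)/n\}$ and $0<\theta<s$. We shall need the bound
$$\int\|g_tu_Av\|^{-\theta/w_j}\,d\mu(A)\lesssim e^{-\theta t}\,\|v\|^{-\theta/w_j}\tag{8}$$
for $t\ge0$, $0<j<d$ and every nonzero decomposable $v\in\bigwedge^j\mathbb R^d$.

Suppose first that $j\le m$. Let $Z$ be a $d\times j$ matrix whose columns have wedge product $v$, and let $Y$ consist of the first $m$ rows of $u_AZ$. Then
$$\|g_tu_Av\|\ge e^{w_jt}\det(Y^TY)^{1/2}.\tag{9}$$
The entries of $Y$ are correlated in a way that depends on $v$. We remove the correlation by factoring out one minor.

Fix a large constant $K$, and choose $(I,J)$ to maximize $K^{|J|}|v_{I,J}|$. Let $Z_0$ be the square block of $u_AZ$ with rows $(I,J)$. It depends only on the rows of $A$ indexed by $I$.

By multilinearity, $\det Z_0-v_{I,J}$ is a sum of boundedly many terms. Each is a product of entries of $A$ times some $\pm v_{I',J'}$ with $|J'|>|J|$, so it has modulus at most $|v_{I,J}|/K$. For $K$ large enough in terms of $d$, it follows that
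$$|\det Z_0|\ge\tfrac12|v_{I,J}|\gtrsim\|v\|.$$

Now condition on all entries of $A$ outside $I^c\times J$, and multiply $u_AZ$ on the right by $Z_0^{-1}$. The rows $(I,J)$ become the standard basis. After reordering the rows, we obtain
$$YZ_0^{-1}=\begin{pmatrix}\mathrm{Id}_{|I|}&0\\ *&X\end{pmatrix},\qquad X_{ir}=A_{ir}+c_{ir}\quad(i\notin I,\ r\in J),$$
where the numbers $c_{ir}$ are fixed by the conditioning. Thus $X$ has independent entries. The Cauchy–Binet formula gives
$$\det(Y^TY)\ge(\det Z_0)^2\det(X^TX)\gtrsim\|v\|^2\det(X^TX),\tag{10}$$
where the last determinant is $1$ if $J$ is empty. The remaining estimate is also proved in Section VI.

**Proposition 2.** *Let $X$ be an $a\times b$ matrix, $a\ge b\ge1$, with independent entries. Suppose that each entry lies in any interval of length $\delta$ with probability $\lesssim\delta^s$. Then $\mathbb E\det(X^TX)^{-\beta/2}\lesssim1$ for $0<\beta<s(a-b+1)$.*

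In (10), we have $a-b+1=m-j+1\ge m/j=1/w_j$. We may therefore take $\beta=\theta/w_j$, and (8) follows from (9) and (10).

For $j>m$, use the identity $\|gv\|=\|g^{-T}{*v}\|$, where $g\in\mathrm{SL}_d(\mathbb R)$ and $*$ is the Hodge star. The map $(g_tu_A)^{-T}$ sends $(y,q)$ to $(e^{-t/m}y,\,e^{t/n}(q-A^Ty))$. The preceding argument then applies with $m,n,j,A$ replaced by $n,m,d-j,-A^T$.

## V. Explicit Constructions and Dimension Bounds

Both constructions pass through a chain of rational subspaces, as in Khintchine's method [2], [10]. Branching along an arithmetic progression of integer vectors is also used by Cheung [4]. The task here is to continue such a chain without leaving the curve or the Cantor set.

### A. The Moment Curve: Proof of Theorem 1

Let $R_0=(n!)^n$, and let $h_0$ be large in terms of $n$. Consider a pair $(E,F)$ of integer polynomials of degree $n$. Write $h$ for the leading coefficient of $F$, and put $\lambda=\log h$. Call the pair *admissible* if:

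a) $F$ is irreducible over $\mathbb Q$, $h\ge h_0$, and $F$ has real roots with $|\alpha_i-i|\le\frac14-\frac4\lambda$;

b) $R(F,E)=R_0$;

c) $h^{-2}\le|E(\alpha_i)|\le h$ and $|E(\alpha_i)|\le\lambda|E(\alpha_k)|$ for $2\le i,k\le n$.

• *Step 1. The first pair.* Take $E=\prod_{i=1}^n(x-i)$ and $F=x^n+pE$, where $p$ is a large prime. Eisenstein's criterion shows that $F$ is irreducible. Its roots are real and tend to $1,\dots,n$ as $p\to\infty$. Moreover,
$$R(F,E)=\prod_{i=1}^nF(i)=R_0,\qquad|E(\alpha_i)|=\alpha_i^n/p.$$
The pair is therefore admissible.

• *Step 2. The children of a pair.* Let $(E,F)$ be admissible, and take $\varepsilon,\tau$ from Proposition 1. Since $\varepsilon E(\alpha_1)\in M$, there is $G\in\mathbb Z[x]$ of degree at most $n$ with
$$G(\alpha_i)=\varepsilon_iE(\alpha_i)\qquad(1\le i\le n).$$
Thus $R(F,G)=R_0$, which gives $\prod_i|b_i|\asymp h^{-2n}$.

Put $B=\max_{i\ge2}|b_i|$ and $L=\lambda B$. By c), $\log L=\tau+O(\lambda)$. Hence
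$$\lambda^2\le\log L\le h^{n-1+o(1)},\tag{11}$$
and in particular $h=L^{o(1)}$. Condition c) and the formula for $\prod_i|b_i|$ also give
$$\frac L{\lambda^2}\lesssim|b_i|\le\frac L\lambda\quad(i\ge2),\qquad h^{-2n}L^{1-n}\lesssim|b_1|\lesssim\lambda^{2n}h^{-2n}L^{1-n}.\tag{12}$$
Lemma 4 applies. The *children* of $(E,F)$ are the pairs $(F,F_\ell)$ with $\ell\in(c+\mathbb Z)\cap[L,2L]$. There are at least $L-1$ of them.

• *Step 3. Every child is admissible.* Write $h'=h\ell$ and $\lambda'=\log h'$. By (11), $\lambda'\ge\lambda^2$. Condition b) holds by the symmetry of the resultant.

By (7), each root moves by at most $2/\lambda$. Since $2/\lambda\le4/\lambda-4/\lambda'$, the new roots satisfy the bound in a).

For $i\ge2$, (7) and (12) give
$$h\lambda^{-2}\lesssim|F(\alpha_i^\ell)|\lesssim h\lambda^{-1}.\tag{13}$$
These values lie in $(R_0,h']$, and their ratios are $O(\lambda)$, hence at most $\lambda'$. This proves c).

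Suppose finally that $F_\ell=P_1P_2$, with $P_1,P_2\in\mathbb Z[x]$ nonconstant. The root $\alpha_1^\ell$ is simple, so we may assume that it is not a root of $P_1$. By (13), the resultant of $P_1$ and $F$ then has modulus greater than $R_0$. It is also an integer dividing $R_0$, which is impossible. By Gauss's lemma, $F_\ell$ is irreducible over $\mathbb Q$.

• *Step 4. Dimension.* To the node $\nu=(E,F)$, attach the interval
$$\Omega_\nu=[\alpha_1-2\rho_\nu,\ \alpha_1+2\rho_\nu],\qquad\rho_\nu=2|b_1|/L.$$
By Lemma 4, the roots $\alpha_1^\ell$ lie within $\rho_\nu$ of $\alpha_1$. They are at least $2r_\nu$ apart, where $r_\nu\le\rho_\nu$ and
$$r_\nu\asymp|b_1|/L^2=L^{-(n+1)+o(1)}.$$

For a child $\nu'$, (11) gives $\rho_{\nu'}\le2e^{-(\lambda')^2}$. On the other hand, $r_\nu\ge e^{-(n+2)\lambda'}$, because $L\le h'$. Thus $4\rho_{\nu'}\le r_\nu$. The children's intervals therefore lie in $\Omega_\nu$ and are at least $r_\nu$ apart.

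By Lemma 1, the limits of branches form a set of packing dimension at least $1/(n+1)$. Removing the countably many algebraic numbers does not change its dimension.

• *Step 5. Approximation.* Let $\xi$ be the limit of a branch, and let $H$ be large. Choose consecutive polynomials $F,F_\ell$ on the branch with $H(F)\le H<H(F_\ell)$. Then $H\lesssim hL$. Since $\xi\in\Omega_\nu$, (12) gives
$$|F(\xi)|\lesssim h\rho_\nu\lesssim\lambda^{2n}h^{1-n}(hL)^{-n}\le h^{-(n-1)+o(1)}H^{-n}.$$
By (11), $\log H\le h^{n-1+o(1)}$. Hence $P=F$ satisfies (1) once $H$ is large enough. $\blacksquare$

### B. The Cantor Set: Upper Bound in Theorem 2

With (8) available, we follow the height function argument of [16] and [6], which was adapted to fractals in [13] and [14].

Fix a large integer $N$, and define $t$ by $e^{td/(mn)}=3^N$. Let $A^{[k]}$ be $A$ truncated after $kN$ digits, and put $\Lambda_k=g_{kt}u_{A^{[k]}}\mathbb Z^d$. Then
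$$\Lambda_{k+1}=g_tu_{B_k}\Lambda_k,$$
where the matrices $B_k$ are independent and distributed as $A^{[1]}$.

We have $g_{kt}u_A=u_{A'}g_{kt}u_{A^{[k]}}$ for some $A'$ with $|A'|\le1$. Therefore (8) also holds with $B_k$ in place of $A$, with a constant independent of $N$. For the same reason, $\operatorname{sys}(\Lambda_k)\to0$ when $A$ is singular.

For a small $\epsilon>0$, put $\omega_j=\epsilon^{j(d-j)}$. For a unimodular lattice $\Lambda$, define
$$\phi(V)=\big(\omega_j/\|V\|\big)^{\theta/w_j},\qquad\Phi(\Lambda)=\max_V\phi(V),$$
where $V$ runs over the primitive sublattices of rank $j$, $0<j<d$.

Suppose that $\Phi(\Lambda)=e^{\theta T}$ with $T\ge0$. Every sublattice of rank $j$ then has covolume at least $\omega_je^{-w_jT}$, including when $j=0$ or $j=d$.

One step $g_tu_{B_k}$ changes all covolumes by a factor bounded in terms of $N$. A sublattice $V\subset\Lambda$ whose image maximizes $\phi$ after the step must therefore satisfy
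$$\|V\|\le C_N\,\omega_je^{-w_jT},\tag{14}$$
with $C_N$ independent of $\epsilon$.

Suppose that two distinct primitive sublattices of rank $j$ satisfy (14), and let $j-i$ be the rank of their intersection. We have
$$\omega_{j-i}\,\omega_{j+i}=\epsilon^{-2i^2}\omega_j^2,\qquad w_{j-i}+w_{j+i}\le2w_j.$$
Hence (3) gives $\epsilon^{-2i^2}\le C_N^2$. We exclude this by choosing $\epsilon<1/C_N$.

There is thus at most one candidate of each rank. Summing (8) over the candidates gives
$$\mathbb E\big[\Phi(\Lambda_{k+1})\mid B_0,\dots,B_{k-1}\big]\le Ce^{-\theta t}\,\Phi(\Lambda_k)\qquad\text{whenever }\Phi(\Lambda_k)\ge1,$$
with $C$ independent of $N$. By iteration and Markov's inequality,
$$\mu\{A:\Phi(\Lambda_k)\ge1\text{ for }k_0\le k\le k_1\}\le C'\,(Ce^{-\theta t})^{k_1},$$
where $C'$ does not depend on $k_1$.

This event is a union of boxes of side $3^{-k_1N}$, each of measure $3^{-smnk_1N}$. The set on which $\Phi(\Lambda_k)\ge1$ for all $k\ge k_0$ therefore has upper box dimension at most
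$$s\,mn-\theta\,\frac{mn}{d}+\frac{\log C}{N\log3}.$$
As $k_0$ varies, these sets cover $\mathrm{Sing}_{m,n}\cap\mathcal C^{m\times n}$. Letting $N\to\infty$ and then $\theta\to s$ proves the upper bound in (2).

### C. The Cantor Set: Lower Bound in Theorem 2

By transposition, we may assume that $n\ge2$. The construction alternates between two phases. First, one row stays near a rational row for a very long time, while the other rows are free. Then an exact relation $Aq+p=0$ takes over and leads to a new rational matrix.

A node of level $k\ge1$ consists of a box $\Omega$, a rational matrix $A^0\in\Omega$ and a time $T_0\ge k$. We require $De^{-T_0/m}\le1/k$, where $D$ is a common denominator of the first row $A^0_1$. Any such triple with $k=1$ serves as the root.

To construct the children, put
$$\eta=\frac{\min\{1,n/m\}}{4k}.$$
Take a large integer $N$, and define $Q=e^{T/n}$ by $D3^{-N}Q=1/k$. Let $S\subset\Omega$ be the box of matrices whose first row agrees with $A_1^0$ in its first $N$ digits. In Steps 2–4, implied constants may depend on the node, but not on $N$. Thus $3^{-N}\asymp Q^{-1}$ and $\mu(S)\asymp Q^{-sn}$.

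• *Step 1. The interval $[T_0,T]$.* The form $(p,q)\mapsto D(p_1+A_1^0q)$ is integer-valued on $\mathbb Z^d$. In the coordinates $(y',q')=g_tu_A(p,q)$, it equals
$$De^{-t/m}y_1'+De^{t/n}(A_1^0-A_1)q'.$$
For $A\in S$ and $T_0\le t\le T$, all its coefficients have modulus at most $1/k$. Its kernel is therefore a sublattice of rank $d-1$ and covolume at most $\sqrt d/k$. Minkowski's theorem gives
$$\operatorname{sys}(g_tu_A\mathbb Z^d)\le C_d\,k^{-1/(d-1)}.\tag{15}$$

• *Step 2. An approximate relation with two large coefficients.* For each $A\in S$, Minkowski's theorem provides a nonzero integer vector $(p,q)$ with
$$|q|\le Q/k,\qquad|Aq+p|\le(Q/k)^{-n/m}.\tag{16}$$
We claim that, outside a subset of $S$ of relative measure $o(1)$ as $N\to\infty$, every such vector satisfies
$$|q_1|,\,|q_2|\ge Q^{1-\eta}.\tag{17}$$

Fix $r\in\{1,2\}$. Let $\Delta$ be the diagonal matrix obtained from $Q^{-\eta/d}g_T$ by multiplying the entry for $q_r$ by $Q^\eta$. Its determinant is one. If $|q_r|<Q^{1-\eta}$, then
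$$\operatorname{sys}(\Delta u_A\mathbb Z^d)\lesssim Q^{-\eta/d}.$$

Parametrize $S$ by $A_{il}=A^*_{il}+\sigma_{il}X_{il}$, with $X\in\mathcal C^{m\times n}$. Here $\sigma_{1l}\asymp Q^{-1}$, and $\sigma_{il}\asymp1$ for $i>1$. The claim will follow from Lemma 3, applied to $\Psi(X)=\Delta u_A$, once its supremum condition is checked.

Let $v\in\bigwedge^j\mathbb Z^d$ be nonzero, with $0<j<d$. Choose $(I,J)$ with $|(u_{A^*}v)_{I,J}|\gtrsim1$. Consider a matching between a set $I'\subset I^c$ and a set $J'\subset J$. In the coordinate $(I\cup I',J\setminus J')$ of $\Delta u_Av$, the product of the matched variables $X_{il}$ has a coefficient of modulus $\gtrsim Q^{\kappa-\eta}$, where
$$\kappa=\frac nm\,|I\cup I'|-|J\setminus J'|-\mathbf 1_{\{1\in I'\}}.$$
There are three cases.

a) If $j<m$, take $J'=J$ and choose $I'$ with $1\notin I'$. Then $\kappa=nj/m>\eta$.

b) If $j\ge m$, take $I'=I^c$. Then $\kappa=d-j-\mathbf 1_{\{1\notin I\}}$. This is at least $1$, unless $j=d-1$ and $1\notin I$.

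c) In the remaining case, $J=\{1,\dots,n\}$. Match row $1$ with a column different from $r$, which is possible because $n\ge2$. The matrix $\Delta$ multiplies the resulting coordinate by $Q^{1+\eta/d}$. The coefficient therefore has modulus $\gtrsim Q^{\eta/d}$.

In every case, some coefficient is bounded below by a positive power of $Q$, uniformly in $v$. A polynomial that is affine in each variable is determined by its values on $\{0,1\}^{m\times n}\subset\mathcal C^{m\times n}$. Its supremum there is thus comparable to its largest coefficient. This verifies the supremum condition for large $N$ and proves the claim.

• *Step 3. Making the relation exact.* Choose an integer $N_2$ with $3^{-N_2}\asymp Q^{-d/m+2\eta}$. Since $3\eta<n/m$, we have $N_2>N$ for large $N$.

Call $A\in S$ *good* if it lies outside the exceptional set of Step 2 and, for every $i$, the digits of $A_{i2}$ in positions $N_2+1$ and $N_2+2$ differ. Good matrices have relative measure at least $2^{-m}-o(1)$ in $S$.

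Let $A$ be good, and take $(p,q)$ as in (16). Choose $N_1$ such that
$$1\le\frac{|q_1|3^{-N_1}}{|q_2|3^{-N_2}}<3.$$
By (17), $3^{-N_1}\lesssim Q^{-d/m+3\eta}$, so $N_1>N$ as well.

Fix a row $i$. Let its first two entries vary in their cylinders of depths $N_1$ and $N_2$, and keep the other entries fixed. By Lemma 2(a), the values of $A_iq+p_i$ fill an interval.

The digit condition places $A_{i2}$ at distance at least $\frac29\,3^{-N_2}$ from both ends of its cylinder. The original value of $A_iq+p_i$ is therefore at distance at least
$$\tfrac29\,|q_2|\,3^{-N_2}\gtrsim Q^{-n/m+\eta}$$
from both ends of the interval. By (16), the interval contains zero when $N$ is large.

We make this adjustment in every row, and then apply Lemma 2(b) to each row. The result is a rational matrix $A'\in S$ with
$$A'q+p=0,\qquad|A'-A|\le r_\nu:=C''Q^{-d/m+3\eta},$$
where $C''$ does not depend on $N$ or $A$.

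• *Step 4. The children.* Take a maximal $5r_\nu$-separated set of good matrices. A ball of radius $5r_\nu$ has measure $\lesssim r_\nu^{smn}$, so the size of this set satisfies
$$N_\nu\gtrsim Q^{-sn}\,r_\nu^{-smn}.\tag{18}$$

For each of its elements, take $A'$ and $(p,q)$ from Step 3. Choose $T_0'\ge T$ large enough for $A'$ to meet the requirements of level $k+1$. For $t\ge T$, we have
$$g_tu_{A'}(p,q)=(0,\,e^{-t/n}q),$$
and this vector has norm at most $1/k$. By continuity, there is a box $\Omega'\subset S$ containing $A'$, of diameter at most $r_\nu$, such that
$$|g_tu_A(p,q)|\le1/k\qquad(A\in\Omega',\ T\le t\le T_0').\tag{19}$$
The triples $(\Omega',A',T_0')$ are the children. Their boxes are at least $r_\nu$ apart.

By (18), we can choose $N$ so large that $N_\nu\ge2$, $r_\nu\le1/k$ and
$$\frac{\log N_\nu}{\log(1/r_\nu)}\ge s\,mn-\frac{sn}{d/m-3\eta}-\frac1k.$$
The right side tends to $s\,mn(1-1/d)$ as $k\to\infty$.

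Along a branch, the intervals $[T_0,T_0']$ cover a half-line. By (15) and (19), the limit of every branch is singular. Lemma 1 now gives the lower bound in (2). $\blacksquare$

## VI. Small-Ball Estimates

### A. The Unit Torus: Proof of Proposition 1

The unit we need corresponds to a return of a straight-line flow to a small neighborhood of the origin in a torus. We bound the volume of this torus and then apply Minkowski's theorem.

• *Step 1. The order.* Write $F=a_0x^n+\dots+a_n$, $\alpha=\alpha_1$ and $\mathbb K=\mathbb Q(\alpha)$. The ring
$$\mathcal O=\{\beta\in\mathbb K:\beta M\subset M\}$$
is an order. Following Birch and Merriman [20], consider the elements
$$\zeta_k=a_0\alpha^k+\dots+a_{k-1}\alpha\qquad(1\le k<n).$$
Clearly $\zeta_k\alpha^i\in M$ for $0\le i\le n-k$. For $n-k<i\le n$, the equation $F(\alpha)=0$ gives
$$\zeta_k\alpha^i=-(a_k\alpha^i+\dots+a_n\alpha^{i+k-n})\in M.$$
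Thus $\mathcal O$ contains the linearly independent elements $1,\zeta_1,\dots,\zeta_{n-1}$. All conjugates of the $\zeta_k$ are $O(h)$, so
$$|\operatorname{disc}\mathcal O|^{1/2}\lesssim h^{n-1}.\tag{20}$$

• *Step 2. The volume.* The field $\mathbb K$ is totally real. By Dirichlet's unit theorem, the vectors $(\log|\varepsilon_i|)_{2\le i\le n}$, for $\varepsilon\in\mathcal O^\times$, form a lattice in $\mathbb R^{n-1}$. Let $\mathcal R$ be its covolume.

Let $D_{\mathbb K}$ be the discriminant of $\mathbb K$. Landau's bound [21] states that the regulator of $\mathbb K$ is $\lesssim D_{\mathbb K}^{1/2}(\log D_{\mathbb K})^{n-1}$.

Put $f=[\mathcal O_{\mathbb K}:\mathcal O]$ and $\mathfrak f=f\mathcal O_{\mathbb K}\subset\mathcal O$. The group $\mathcal O_{\mathbb K}^\times/\mathcal O^\times$ embeds in $(\mathcal O_{\mathbb K}/\mathfrak f)^\times/(\mathcal O/\mathfrak f)^\times$. At most $n$ maximal ideals of $\mathcal O$ lie above each rational prime. Hence
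$$[\mathcal O_{\mathbb K}^\times:\mathcal O^\times]\le f\prod_{p\mid f}(1-1/p)^{-n}\lesssim f\,(\log2f)^n.$$
Since $\operatorname{disc}\mathcal O=f^2D_{\mathbb K}$, (20) gives $\mathcal R\le h^{n-1+o(1)}$.

• *Step 3. The return.* Let $N=\lceil(\log h)^4\rceil$. The inequalities
$$|x_i-x_n|\le1/N\quad(2\le i<n),\qquad|x_n|\le N^{n-2}\mathcal R$$
define a compact symmetric convex body of volume $2^{n-1}\mathcal R$. By Minkowski's theorem, it contains the nonzero logarithmic vector $x$ of some $\varepsilon_*\in\mathcal O^\times$.

Only finitely many algebraic integers of degree at most $n$ have all their conjugates in a given bounded set. Hence $|x|\gtrsim1$, and so $|x_n|\gtrsim1$ when $h$ is large. Replacing $\varepsilon_*$ by its inverse if necessary, we may assume that $x_n>0$.

Take $\varepsilon=\varepsilon_*^N$ and $\tau=Nx_n$. Then $\big|\log|\varepsilon_i|-\tau\big|\le1$ for $i\ge2$, and $N\lesssim\tau\le N^{n-1}\mathcal R$. This proves the proposition. $\blacksquare$

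### B. Gram Determinants: Proof of Proposition 2

As in [1, Section VI], we expose one column at a time. Let $x_1,\dots,x_b$ be the columns of $X$, and let $d_k$ be the distance from $x_k$ to the span of the earlier columns. Gram–Schmidt orthogonalization gives
$$\det(X^TX)^{1/2}=d_1\cdots d_b.$$

• *Step 1. The $k$-th column.* Condition on $x_1,\dots,x_{k-1}$, and let $W$ be a subspace of dimension $k-1$ containing them. Choose $k-1$ coordinates on which a basis of $W$ has a minor of largest modulus. By Cramer's rule, $W$ is the graph over these coordinates of a linear map whose entries have modulus at most one.

Condition also on these coordinates of $x_k$. If $d_k\le\delta$, each of the other $a-k+1$ coordinates lies in a prescribed interval of length $O(\delta)$. By independence,
$$\mathbb P(d_k\le\delta\mid x_1,\dots,x_{k-1})\lesssim\delta^{s(a-k+1)}.$$

• *Step 2. The product.* Since $\beta<s(a-k+1)$ for every $k\le b$, Step 1 gives
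$$\mathbb E\big(d_k^{-\beta}\mid x_1,\dots,x_{k-1}\big)\lesssim1.$$
Integrating over $x_b,x_{b-1},\dots,x_1$, in this order, proves the proposition. $\blacksquare$

## VII. Conclusion and Perspectives

We have shown that every moment curve of degree at least two contains transcendental singular points. We have also shown that restricting the entries to the middle-third Cantor set multiplies the packing dimension of the singular matrices by exactly $\log2/\log3$.

Three questions are not settled here. The first is whether the logarithm in (1) can be replaced by a power of $H$ when $n\ge3$. In our construction, the logarithm comes from the size of the regulator. The second is whether every nondegenerate curve contains nontrivial singular points. Our proof uses the fact that the degree of the moment curve equals the ambient dimension. The third is the Hausdorff dimension requested in [12], for which (2) gives only an upper bound.

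## Appendix

*Proof of Lemma 2.* (a) Since $1-\mathcal C=\mathcal C$, we may take $\gamma\in[1,3]$. The map $(x,y)\mapsto x+\gamma y$ sends the four corner subsquares of $[0,1]^2$ of side $1/3$ to intervals of length $(1+\gamma)/3$. Their left endpoints are $0$, $2/3$, $2\gamma/3$ and $2(1+\gamma)/3$, so they cover $[0,1+\gamma]$. Iteration and compactness give $\mathcal C+\gamma\mathcal C=[0,1+\gamma]$.

(b) Let $x^{(k)}\in\mathcal C^n$ be obtained by deleting the first $k$ digits of each coordinate of $x$. Since $x^{(k)}-3^kx\in\mathbb Z^n$, the numbers $q\cdot x^{(k)}$ form a bounded sequence of integers. There are therefore arbitrarily large $k<k'$ at which it takes the same value $z$.

Write $x^{(k)}=\beta+3^{k-k'}x^{(k')}$. The solution $y$ of $y=\beta+3^{k-k'}y$ is a point of $\mathcal C^n$ with periodic digits. Both $z$ and $q\cdot y$ solve the equation $w=q\cdot\beta+3^{k-k'}w$, so they are equal.

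Let $x'$ have the first $k$ digits of $x$, followed by those of $y$. Then $x'$ is rational, $q\cdot x'=q\cdot x$ and $|x'-x|\le3^{-k}$. $\blacksquare$

*Proof of Lemma 3.* Besides the supremum condition, [17, Theorem 4.3] has two hypotheses. The measure must be doubling, which holds for $\mu$. The functions $f=\|\Psi(\cdot)v\|$ must satisfy, uniformly over balls $\mathcal B$ centered on the support of $\mu$,
$$\mu\Big\{X\in\mathcal B:\ f(X)<\delta\sup_{\mathcal B\cap\operatorname{supp}\mu}f\Big\}\lesssim\delta^{\alpha}\,\mu(\mathcal B).\tag{21}$$
The theorem then gives the conclusion of the lemma with exponent $\alpha$. We check (21) for $\alpha=s/2$.

For one Cantor entry $x$, the interval bound of Section III-C gives
$$\mathbb E\,|ax+b|^{-s/2}\lesssim\max\{|a|,|b|\}^{-s/2}.$$
Let $P$ be a nonzero polynomial that is affine in each variable, and let $\|P\|$ be the largest modulus of its coefficients. Integrating one variable at a time gives $\int|P|^{-s/2}\,d\mu\lesssim\|P\|^{-s/2}$. Applying this to the coordinates of $\Psi(X)v$ and rescaling proves (21) on every box with equal sides.

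Finally, the part of a ball $\mathcal B$ that lies in the support is covered by boundedly many such boxes, each of measure $\lesssim\mu(\mathcal B)$. These boxes have a common side, and lie within a bounded multiple of that side from one another. The suprema of $f$ on them are therefore comparable, and (21) follows. $\blacksquare$
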